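\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Deg}{Deg}

\title{A geometric proof of Craven's formula for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Craven conjectured a formula for the degree in which a unipotent character occurs in the cohomology of a periodic Deligne--Lusztig variety. We prove it for all classical groups, over every finite field, for every slope and every unipotent $e$-cuspidal pair.

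The method is borrowed from the geometric construction of HOMFLYPT homology by Webster and Williamson. We regard the cohomology as an invariant of a closed braid, give it a second grading by weights, and compute it by changing one crossing at a time.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{periodic Deligne--Lusztig varieties} of a finite reductive group $G^F$ are the varieties which appear in the geometric form of Brou\'e's abelian defect group conjecture. There is one, $Y_\nu$, for each positive fraction $\nu=\kappa/e$ in lowest terms and each $e$-split Levi subgroup $L$. If $\lambda$ is an $e$-cuspidal unipotent character of $L^F$, two things are expected of the $\overline{\mathbb Q}_\ell$-cohomology $H^*_c(Y_\nu)\otimes_{L^F}\lambda$:
\begin{itemize}
\item each irreducible character $\chi$ of $G^F$ occurs in at most one degree \cite{BM,DM14};
\item this degree can be read off from the zeros of the degree polynomial $\Deg\chi$ \cite{Cr}.
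\end{itemize}

Let $a_\chi$ and $A_\chi$ be the valuation and the degree of $\Deg\chi$. For a polynomial $f$, let $Z_\nu(f)$ be the number of $\theta\in[0,\nu]$ with $f(e^{2\pi i\theta})=0$, counted with multiplicity and with the two endpoints counted half. We set $Z_0=0$. Craven's function is
\[
\pi_\nu(\chi)=\nu(a_\chi+A_\chi)+Z_\nu(\Deg\chi).
\]

\begin{thm}\label{main}
Let $(G,F)$ be of type $A_n$, ${}^2\!A_n$, $B_n$, $C_n$, $D_n$ or ${}^2\!D_n$ over any finite field. Let $\nu=\kappa/e>0$, and let $(L,\lambda)$ be a unipotent $e$-cuspidal pair. If $\chi$ occurs in $H^i_c(Y_\nu)\otimes_{L^F}\lambda$, then
\[
i=2\dim Y_\nu-\pi_\nu(\chi)+\pi_\nu(\lambda).
\]
\end{thm}

By Poincar\'e duality, $\chi$ lies in degree $\pi_\nu(\chi)-\pi_\nu(\lambda)$ of ordinary cohomology, which is Craven's conjecture. (He counts the endpoint $\nu$ fully. The difference is the same, since $\Deg\chi$ and $\Deg\lambda$ vanish to the same order there \cite{BMM}.) We make no claim about the exceptional types.

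Individual cohomology groups have been computed for Coxeter elements by Lusztig \cite{Lu76}, in rank two by Digne, Michel and Rouquier \cite{DMR}, for the full twist by Bonnaf\'e, Dudas and Rouquier \cite{BDR}, and in further special cases such as those of \cite{DM06}. For $\mathrm{GL}_n$ and $\kappa=1$, Dudas \cite{Du} reduced Craven's formula to the full twist, so that case follows from \cite{BDR}. Recently Eteve \cite{Et} proved the first expectation above in all types, for suitable roots of the full twist and non-extendable periodic elements. His theorem shows that the degree is unique, but does not say what it is. We do not use it. For classical groups we obtain both expectations at once, for every $(L,\lambda)$.

\subsection{} Theorem \ref{main} comes from a more explicit statement. Unipotent characters $\chi_\La$ of classical groups are labeled by symbols $\La$, which are configurations of beads on one or two rows. To a pair $z=(d,m)$ of coprime integers with $d\ge1$ and $m\geq 0$ we attach in Section \ref{sec:var} a slope $\nu(z)$, a variety $Y_z$ which induces from rank $k$ to rank $k+d$, and a notion of \textbf{$z$-move} on symbols. A $z$-move adds a hook or a cohook of length $d$.

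\begin{thm}\label{step}
We have $H^*_c(Y_z)\otimes_{L^F}\chi_\La=\bigoplus\chi_{\La'}$, summed over the $z$-moves $\La\to\La'$. With $\nu=\nu(z)$, the summand $\chi_{\La'}$ lies in degree $2\dim Y_z-\pi_\nu(\La')+\pi_\nu(\La)$, and it is pure of weight $2\dim Y_z-2\nu(a_{\La'}+A_{\La'}-a_\La-A_\La)$.
\end{thm}

Steps of different slopes can be composed, so this also computes the cohomology of many varieties which are not periodic. For example, in the Weyl group of type $B_n$ let $b_{k,d}=s_k\cdots s_1s_0s_1\cdots s_{k+d-1}$. This is the step $z=(d,1)$.

\begin{cor}
Let $G$ have type $B_n$ or $C_n$, let $n=d_1+\dots+d_r$, and let $w=b_{0,d_1}b_{d_1,d_2}\cdots b_{n-d_r,d_r}$. Then $H^*_c(X(w))=\bigoplus\chi_{\La_r}$, summed over the chains $\La_0\to\dots\to\La_r$ in which $\La_0$ is a fixed symbol of rank $0$ and the $j$th arrow adds a $d_j$-cohook. Such a chain contributes in degree
\[
2\ell(w)-\sum_j\big(\pi_{1/(2d_j)}(\La_j)-\pi_{1/(2d_j)}(\La_{j-1})\big).
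\]
\end{cor}

These $w$ include an element of minimal length in every elliptic conjugacy class \cite[\S3.4]{GP}.

\subsection{} Webster and Williamson \cite{WW} attach a mixed sheaf to a braid, close the braid by taking cohomology equivariant for conjugation, and extract an extra grading from the weight filtration. We close the braid along the graph of Frobenius instead. Weights then do two jobs:
\begin{itemize}
\item The weight filtration on the sheaf of the half twist determines the difference between degree and weight when $d=1$ (Section \ref{sec:half}).
\item When $d>1$, the braid of $Y_z$ is the smoothing of the unique crossing between two shorter torus braids (Section \ref{sec:cross}). The weights in the resulting skein exact sequence force it to have only one solution (Section \ref{sec:d}).
\end{itemize}

\subsection*{Acknowledgments} Besides \cite{WW}, we borrow three ideas. The use of cells in Section \ref{sec:half} follows the strategy of \cite{BDR}. The exact sequence of Section \ref{sec:cross} is a parabolic version of one in \cite{DMR}. The choice of crossing is suggested by Morton and Samuelson's commutator relation in the skein algebra of the torus \cite{MS}.

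\section{The varieties and their braids}\label{sec:var}

Unipotent characters do not see the center, so we take $G$ adjoint. Let $(W,S)$ be its Weyl group and $N$ its number of positive roots. Bold letters denote lifts to the braid monoid, and dots denote Tits lifts to $G$. For $I\subset S$, let $P_I=L_IV_I$ be the standard parabolic subgroup and $w_I$ the longest element of $W_I$. Put $\tau=\bw_I^{-2}\bw_0^2$.

\subsection{} A \textbf{ribbon} from $I_0$ to $I_r$ is a product $\bw_1\cdots\bw_r$ in which $w_i$ maps the simple roots of some $I_i\subset S$ onto those of $I_{i-1}$. Inverting the ribbons gives the \textbf{ribbon groupoid}. An \textbf{$I$-braid} is an element $\beta=\bw_1\cdots\bw_r\phi$, where $\phi$ is a diagram automorphism with $\phi^2=1$ and the ribbon goes from $I$ to $\phi(I)$. The automorphism $\phi$ specifies the Frobenius $F$. Put
\[
\tilde Y(\beta)=\{(g_iV_{I_i})_{0\le i\le r}\mid g_{i-1}^{-1}g_i\in V_{I_{i-1}}\dot w_iV_{I_i},\ \ g_rV_{I_r}=F(g_0V_I)\}.
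\]
This variety is smooth of dimension $\ell(\beta)$ and depends only on $\beta$ \cite[\S7]{DM14}. It has commuting actions of $G^F$ and of the fixed points of $\dot w_1\cdots\dot w_rF$ on $L=L_I$, which we denote by $L^F$. For unipotent characters $\chi$ of $G^F$ and $\psi$ of $L^F$, let
\[
M_\beta(\chi,\psi)=\Hom_{G^F}\big(\chi,H^*_c(\tilde Y(\beta))\otimes_{L^F}\psi\big).
\]
We pass to the associated graded of the weight filtration, so this space is bigraded. It is convenient to use the following coordinates.

\begin{defi}
A class in $M_\beta$ of degree $i$ and weight $j$ has
\[
\omega=j-\ell(\beta),\qquad \delta=i-j/2-\ell(\beta).
\]
\end{defi}

Replacing each $G/V_J$ by $\cY_J=G/V_JZ(L_J)$ gives a variety $Y(\beta)$. It is induced from $\tilde Y(\beta)$ along $L^F\to L_{\rm ad}^F$, and so gives the same $M_\beta$.

We will use transitivity \cite[\S7]{DM14}. Suppose that $I\subset J$, that $\beta$ is a $J$-braid, and that $\alpha$ is a ribbon in $W_J$ such that $\alpha\beta$ is an $I$-braid. Then $\tilde Y(\alpha\beta)\cong\tilde Y(\beta)\times_{L_J^F}\tilde Y_{L_J}(\alpha)$, and therefore
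\begin{equation}\label{trans}
M_{\alpha\beta}(\chi,\psi)=\bigoplus_\theta M_\beta(\chi,\theta)\otimes M_\alpha(\theta,\psi).
\end{equation}
We abbreviate the right side to $(M_\beta M_\alpha)(\chi,\psi)$.

\subsection{}\label{sec:periodic} An $e$-split Levi subgroup is represented by a subset $I$ and an element $w\phi$ permuting the simple roots of $I$, for which there is a vector $\xi$ in the complexified reflection representation with stabilizer $W_I$ and $w\phi\,\xi=e^{2\pi i\nu}\xi$. We may assume that $\operatorname{Re}\xi$ lies in the open face of type $I$ of the dominant chamber.

A path of vectors with stabilizer $W_I$ defines a morphism of the ribbon groupoid, which depends only on its homotopy class. Along the path $e^{2\pi i\theta}\xi$, $0\le\theta\le\nu$, every root not vanishing on $\xi$ turns in the positive direction. So this path defines an $I$-braid $\beta_\xi$, and $\beta_\xi^e=\tau^\kappa\phi^e$. The \textbf{periodic variety} is $Y_\nu=\tilde Y(\beta_\xi)$; compare \cite[\S8]{DM14}. For $\nu\le 1/2$ it is an ordinary Deligne--Lusztig variety. We prove Theorem \ref{main} for every choice of $\xi$.

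\subsection{} Now let $G$ be classical on $n=k+d$ coordinates, and let $I$ be the subsystem of the same type on the first $k$ coordinates. We call $n$ and $k$ the ranks. Let $s_i$ exchange the coordinates $i$ and $i+1$. Let $\bs_0$ be $1$ in type $A$, the remaining generator in types $B$ and $C$, and the diagram automorphism $\gamma$ in type $D$. The elements
\[
t=\bs_k\cdots\bs_1\bs_0\bs_1\cdots\bs_k,\qquad \sigma_i=\bs_{k+i}\quad(1\le i<d)
\]
commute with the braid group of $W_I$. They satisfy the relations of the braid group of $d$ points in an annulus, in which $t$ carries the innermost point around the hole. The element $\rho=t\sigma_1\cdots\sigma_{d-1}$ is the rotation by $1/d$ of a turn.

For $z=(d,m)$ as in the introduction, set $\beta_z=\rho^m\eta$, $Y_z=\tilde Y(\beta_z)$ and $M_z=M_{\beta_z}$. The element $\eta$, the slope, and a constant $c$ are given by the following table.
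\[
\begin{array}{c|cccc}
 & A & {}^2\!A & B,\ C & D,\ {}^2\!D\\ \hline
\eta & 1 & \bw_I^{-1}\bw_0\phi & 1 & 1\text{ or }\gamma\\
\nu(z) & m/d & m/d+1/2 & m/(2d) & m/(2d)\\
c & 1&1&2&2
\end{array}
\]
In the last column $\eta=\gamma$ exactly when the group of rank $k$ is twisted, which requires $k\ge1$. In all cases $\eta$ commutes with $t$ and the $\sigma_i$, and $\ell(\beta_z)=2\nu(z)(N_G-N_L)$.

\subsection{}\label{sec:symbols} We recall the combinatorics from \cite[Chapter 4]{GM}. A \textbf{site} is a pair $(b,r)\in\Z\times\Z/2$, with \textbf{position} $b$ and \textbf{row} $r$. In type $A$ we use only row $0$. A \textbf{symbol} is a finite set of sites with $b\geq0$, called beads. The number of beads is fixed, large, and of the parity appropriate to the type. Outside type $A$, a position holding exactly one bead is a \textbf{single}.

Let $\chi_\La$ be the sum of the unipotent characters labeled by $\La$. It is unchanged when the rows are exchanged. It is irreducible unless the two rows are equal, which happens only in type $D$. In that case it has two constituents of the same degree; in rank $0$ we accordingly take it to be twice the trivial character. Each constituent has degree
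\begin{equation}\label{deg}
\Deg\La=C\,\frac{[n]!\ \prod_{\{(b,r),(b',r')\}\subset\La}\big(q^b-(-1)^{r-r'}q^{b'}\big)}{E\ \prod_{(b,r)\in\La}[b]!},\qquad [b]!=\prod_{j=1}^b(q^{cj}-1).
\end{equation}
Here $C$ is a constant times a power of $q$, whose exponent depends only on the number of beads. The factor $E$ is $q^n+1$ for $D_n$, is $q^n-1$ for ${}^2\!D_n$, and is $1$ otherwise. For ${}^2\!A$ one replaces $q$ by $-q$.

We let $z$ translate sites by $(d,m\bmod 2)$, or by $(d,0)$ in type $A$. A \textbf{$z$-move at $b$} takes a bead $u$ in position $b$ to the site $u+z$, which must be vacant. Let $h_z(\chi,\La)$ be the number of $z$-moves from $\La$ to a symbol of $\chi$.

If $z=(1,m)$ with $m<c$, then $Y_z$ is an ordinary Deligne--Lusztig variety. The hook and cohook formulas for Lusztig induction, due to Asai outside type $A$, say in this case that \cite[\S4.6]{GM}
\begin{equation}\label{asai}
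\text{the Euler characteristic of $M_z(\chi,\chi_\La)$ is $\pm h_z(\chi,\La)$.}
\end{equation}

Write $\Delta$ for the change in a quantity from $\La$ to $\chi$. Theorem \ref{step} says that $M_z(\chi,\chi_\La)$ has dimension $h_z(\chi,\La)$ and is concentrated in the bidegree
\begin{equation}\label{pred}
\omega=2\nu\,\Delta(N-a-A),\qquad \delta=-\Delta Z_\nu(\Deg),\qquad\text{where }\nu=\nu(z).
\end{equation}

\begin{ex}
Take type $C$, $k=0$ and $z=(2,1)$, so that $Y_z$ covers the Coxeter variety of $C_2$ and $\nu=1/4$. The four moves give the characters of degrees $1$, $\frac12q(q+1)^2$, $q^4$ and $\frac12q(q-1)^2$. The values of $\pi_\nu$ are $0,1,2,2$. So these characters lie in $H^4_c,H^3_c,H^2_c,H^2_c$, in agreement with \cite{Lu76}.
\end{ex}

\section{Decategorification}

We first record what point counting says about $M_\beta$. Put $f_\chi=2N-a_\chi-A_\chi$, and define $f_\psi$ likewise using $L$. These numbers are constant on families.

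\begin{prop}\label{virtual}
Let $G$ be classical.
\begin{enumerate}
\item The Euler characteristic of $M_\beta(\chi,\psi)$ is unchanged when $\beta$ is multiplied by $\tau$. It is also unchanged when $\beta$ is conjugated in the ribbon groupoid and $\psi$ is transported accordingly.
\item Suppose that $\beta^2=\tau^j$. After cancellation, the virtual Frobenius module $\sum(-1)^iM^i_\beta(\chi,\psi)$ is pure of weight $j(f_\chi-f_\psi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be sufficiently divisible and $Q=q^r$. Each ribbon $\alpha$ gives an intertwining operator $T_\alpha$ between the spaces of functions on the sets $(G/V_J)(\mathbb F_Q)$. We use two standard facts.

First, $T_\tau$ acts by $Q^{f_{\chi'}-f_{\psi'}}$ on the multiplicity space $E_{\chi'\psi'}$ of a pair of unipotent characters of $G(\mathbb F_Q)$ and $L(\mathbb F_Q)$. When $\psi'$ is cuspidal, this is the usual formula for the scalar by which the full twist acts in a representation of the Howlett--Lehrer Hecke algebra (see \cite{BM} and \cite[Chapter 9]{GP}). The general case is a quotient of two such. Since every ribbon divides a power of $\tau$, all $T_\alpha$ are invertible on these spaces.

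Second, the Shintani descent $\mathrm{Sh}\,\chi'$ of an $F$-stable unipotent character is a root of unity times an almost character of the same family, and the descents of other characters have no unipotent constituent \cite{Sh}. In classical groups the coefficients of almost characters are rational and independent of $r$.

Apply Lang's theorem in $G$ and in $L$. It identifies the number of fixed points of $(g,l)F^r$ on $\tilde Y(\beta)$ with the trace of $(g',l')T_\beta F$ on functions on $(G/V_I)(\mathbb F_Q)$, where $g'$ and $l'$ are the Shintani correspondents of $g$ and $l$. By the trace formula,
\[
\sum_{\chi,\psi,i}(-1)^i\operatorname{Tr}\big(F^r,M^i_\beta(\chi,\psi)\big)\,\chi\otimes\bar\psi=\sum_{\chi',\psi'}\operatorname{Tr}(T_\beta F,E_{\chi'\psi'})\ \mathrm{Sh}\,\chi'\otimes\overline{\mathrm{Sh}\,\psi'}.
\]
The right side is invariant under conjugation of $\beta$. Multiplying $\beta$ by $\tau$ multiplies the coefficient of $\chi\otimes\bar\psi$ by $Q^{f_\chi-f_\psi}$, for all the $r$ considered. This only rescales the eigenvalues of Frobenius, which proves (1).

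If $\beta^2=\tau^j$, the eigenvalues of $T_\beta F$ on $E_{\chi'\psi'}$ are roots of unity times $Q^{j(f_{\chi'}-f_{\psi'})/2}$. Divide the coefficient of $\chi\otimes\bar\psi$ by $Q^{j(f_\chi-f_\psi)/2}$. By the right side, the result has bounded denominator and is bounded in every complex embedding. By the left side, it has the form $\sum n_i\alpha_i^r$ and lies in a fixed number field. So it takes finitely many values, and the $\alpha_i$ which do not cancel are roots of unity.
\end{proof}

\section{Mixed sheaves and the half twist}\label{sec:half}

\subsection{} Let $\cB$ be the flag variety. We work with $G$-equivariant mixed complexes on $\cB\times\cB$, under convolution. Weights are meant in the sense of complexes \cite{BBD}, and $\Hom$ is taken after extending scalars. For $y\in W$ let $\IC_y$ be the intersection complex, normalized to be pure of weight $0$. Let $\mathcal T$ be the extension by zero of the constant sheaf on the open orbit. This is the invertible sheaf attached to the half twist $\bw_0$.

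The closure of a complex $K$ is
\[
\HH(K)=H^*\big(\cB,(1,F)^*K\big),
\]
and we write $\HH(K)_\chi$ for the multiplicity space of $\chi$. The map $\Gamma=(1,F)\colon G^F\backslash\cB\to G\backslash(\cB\times\cB)$ is representable and smooth, because $dF=0$.

Order the two-sided cells so that $\{w_0\}$ is the smallest. The complexes whose constituents $\IC_y$ all have $y\preceq\bc$ form an ideal for convolution, and so do those with $y\prec\bc$. Let $a(\bc)$ be the value of Lusztig's $a$-function on $w_0\bc$. We need two results as black boxes.
\begin{enumerate}
\item[(C1)] Each unipotent $\chi$ has a cell $\bc$, with $a(\bc)=a_\chi$, such that $\HH(\IC_y)_\chi$ is nonzero for some $y\in\bc$ and is zero for all $y\prec\bc$ \cite[Theorems 3.8 and 4.23]{Lu84}.
\item[(C2)] For $y\in\bc$, the perverse cohomology of $\IC_y*\mathcal T$ has exactly one constituent in $\bc$. Placed in its degree, this constituent has weight $-a(\bc)$. The degree is determined in \cite[\S4]{BFO} (see also \cite{BDR}), and the Tate twist then follows from \cite{Ma}.
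\end{enumerate}

\begin{prop}\label{halftwist}
Let $K$ be pure of weight $0$ and let $j\in\Z$. Then $\HH^i(K*\mathcal T^j)_\chi$ is pure of weight $i-ja_\chi$.
\end{prop}

\begin{proof}
Let $p\colon G^F\backslash\cB\to G^F\backslash\mathrm{pt}$ be the projection, and let $g$ be the relative dimension of $\Gamma$. The complex $\Phi=\Gamma_!p^*\chi[2g](g)$ has weights $\le0$, and $\HH(-)_\chi=\Hom^\bullet(\Phi,-)$.

We claim that all constituents of $\Phi$ lie in cells $\preceq\bc$. By (C1) and the semisimplicity of representations of $G^F$, $\Phi$ is geometrically a summand of a shift of $\Gamma_!p^*p_*\Gamma^*\IC_y$ for some $y\in\bc$. By base change, this complex is a pushforward from $G^F\backslash(\cB\times\cB)$. Stratify that space by the relative position $v$ of the two flags. The map $(B,B')\mapsto(B,B',FB',FB)$ sends a stratum to the stack of quadruples modulo $G$ whose first and last pairs are in positions $v$ and $\phi(v)^{-1}$.

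The direct image of the constant sheaf under this map is pulled back from an equivariant complex on the product of these two orbits. The stabilizers are connected, so its cohomology sheaves are constant. Thus the stratum contributes an iterated extension of shifts of a convolution $K_1*\IC_y*K_2$. This proves the claim.

Put $\Psi=\Phi*\mathcal T^{-j}$. Its constituents lie in cells $\preceq\bc$, and by (C2) those in $\bc$ have weight $\le ja_\chi$. By (C1), $\Hom^\bullet(\Psi,\IC_y)=\HH(\IC_y*\mathcal T^j)_\chi$ vanishes for $y\prec\bc$.

Let $w$ be the largest weight of $\Psi$, attained in ${}^p\!H^i\Psi$. Let $P$ be an isotypic summand of the top quotient of the weight filtration of ${}^p\!H^i\Psi$. Consider the spectral sequence from $\Ext^*({}^p\!H^*\Psi,P)$ to $\Hom^\bullet(\Psi,P)$. The projection onto $P$ has weight $0$, while its differentials lie in the groups $\Ext^{r}({}^p\!H^{i+r-1}\Psi,P)$, which have weights $\ge1$. So it survives, and $P$ belongs to $\bc$. Hence $w\le ja_\chi$.

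It follows that $\HH^i(K*\mathcal T^j)_\chi=\Hom^i(\Psi,K)$ has weights $\ge i-ja_\chi$. Up to shifts and twists of total weight $0$, Verdier duality commutes with $\HH$ and exchanges $\mathcal T$ with $\mathcal T^{-1}$. The same bound for $-j$ and $\bar\chi$ therefore gives the opposite inequality.
\end{proof}

\subsection{} We can now treat a single strand.

\begin{prop}\label{one}
Theorem \ref{step} holds when $d=1$.
\end{prop}

\begin{proof}
Here $\beta_z=\bw_I^{-j}\bw_0^j\phi$ with $j=2\nu(z)$, and $\beta_z^2=\tau^j$. For $y\in W_I$, the isomorphism of varieties behind \eqref{trans} gives
\[
\HH_G(\IC_y*\mathcal T_G^j)_\chi=\bigoplus_\psi M_z(\chi,\psi)\otimes\HH_L(\IC_y*\mathcal T_L^j)_\psi .
\]
Since $\mathcal T_L$ is invertible, for each $\psi$ the last factor is nonzero for some $y$. Proposition \ref{halftwist}, applied to $G$ and to $L$, shows that $M^i_z(\chi,\psi)$ is pure of weight $i-j\Delta a$.

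So nothing cancels in the virtual Frobenius module. By Proposition \ref{virtual}(2), the weight is $j\Delta(2N-a-A)$, and the degree is then $j\Delta(2N-A)$. This is \eqref{pred}, because the zeros of $\Deg$ are stable under complex conjugation and so $Z_{j/2}(\Deg)=j(A-a)/2$.

The dimension is now the absolute value of the Euler characteristic. Since $\beta_{(1,m+c)}=\tau\beta_{(1,m)}$, it equals $h_z$ by Proposition \ref{virtual}(1) and \eqref{asai}.
\end{proof}

\section{Analyzing a single crossing}\label{sec:cross}

\subsection{} Call $s\in S\setminus I$ \textbf{free} if it commutes with $I$. The $\sigma_i$ are lifts of free reflections. If $s$ is free, then $\dot s$ acts trivially on $L_{\rm ad}$, and the root $\mathrm{SL}_2$ of $s$ makes $\cY_I$ the total space of a $\mathbb P^1$-bundle. Two points are in position $s$ exactly when they are distinct and lie in the same fiber.

\begin{lemma}\label{conj}
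Let $\beta,\beta'$ be $I$-braids with $\alpha\beta=\beta'\alpha$, where $\alpha$ is a product of lifts of free reflections. Then $M_\beta\cong M_{\beta'}$.
\end{lemma}

\begin{proof}
A ribbon gives an equivariant kernel $K$, the direct image with compact support of the constant sheaf on its variety of chains. The cohomology of $Y(\beta)$ is that of $(1,F)^*K_\beta$. The kernel $K_{\bs}$ is the extension by zero from the complement of the diagonal of a $\mathbb P^1$-bundle, so it is invertible. Hence $K_{\beta'}\cong K_\alpha*K_\beta*K_{\phi(\alpha)}^{-1}$. The universal homeomorphism $(y_0,y_1)\mapsto(y_1,Fy_0)$ moves the first factor to the end, where it becomes $K_{\phi(\alpha)}$ and cancels.
\end{proof}

Let $\mathsf C$ be the two-dimensional space with basis in bidegrees $(\omega,\delta)=(\pm1,0)$.

\begin{lemma}\label{skein}
Let $s$ be free, and put $\beta_j=\alpha\bs^j\beta$ for an $I$-braid $\beta$ and a ribbon $\alpha$ from $I$ to $I$. There is a long exact sequence
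\[
\cdots\to M_{\beta_1}\otimes\mathsf C\to M_{\beta_2}\to M_{\beta_0}\to M_{\beta_1}\otimes\mathsf C\to\cdots .
\]
All maps preserve $\omega$. The map $M_{\beta_2}\to M_{\beta_0}$ raises $\delta$ by $1$, and the others preserve $\delta$.
\end{lemma}

\begin{proof}
The factor $\bs^2$ contributes three points $y\ne y'\ne y''$ of one fiber. The closed locus $y=y''$ is an $\mathbb A^1$-bundle over $Y(\beta_0)$. Its complement is a $\mathbb G_m$-torsor over $Y(\beta_1)$, associated to the $Z(L)$-torsor $G/V_I\to\cY_I$ by the root of $s$. The variety $Y(\beta_1)$ is a disjoint union of finite \'etale quotients of $\tilde Y(\beta_1)$, on which this torsor is trivial. So its Chern class vanishes, and the complement contributes $M_{\beta_1}\otimes H^*_c(\mathbb G_m)$.

Now take the exact sequence of the open and closed parts. The classes of $H^*_c(\mathbb G_m)$ have (degree, weight) equal to $(1,0)$ and $(2,2)$, that of $H_c^*(\mathbb A^1)$ has $(2,2)$, and $\ell(\beta_j)=\ell(\beta_0)+j$. This gives the stated bidegrees.
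\end{proof}

\subsection{} If $d\ge2$, then $z$ is uniquely the sum of $x=(d_1,m_1)$ and $y=(d_2,m_2)$ with $d_i\ge1$, $m_i\ge0$ and $d_1m_2-d_2m_1=1$. We call these the \textbf{parents} of $z$. No fraction with denominator less than $d$ lies strictly between $m_1/d_1$ and $m_2/d_2$.

\begin{prop}\label{les}
There is a long exact sequence, with bidegrees as in Lemma \ref{skein},
\[
\cdots\to M_z\otimes\mathsf C\to M_yM_x\to M_xM_y\to M_z\otimes\mathsf C\to\cdots .
\]
\end{prop}

\begin{proof}
Since $m\ge1$, the braid $\rho^m\sigma_{d-1}^{-1}$ is positive. Apply Lemma \ref{skein} to $\beta_j=\rho^m\sigma_{d-1}^{j-1}\eta$. It remains to identify $\beta_0$ and $\beta_2$.

Project the closure of the annular braid $\rho^m\sigma_{d-1}^{\pm1}$ to the torus with coordinates angle and time. The diagram has one crossing. The underlying permutation is a $d$-cycle times a transposition, so there are two components and the crossing is between them. Thus the components are embedded curves which meet once and whose classes sum to $z$. These classes are $x$ and $y$. One component lies entirely over the other, so we can push it into the outer half of the annulus and the other into the inner half.

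Let $(d',m')$ be the inner class and $(d'',m'')$ the outer one. Sort the base points so that the inner ones come first. This conjugates our braid by a shuffle in the $\sigma_i$, all of whose crossings have the same sign. The result is $\rho'^{\,m'}\rho''^{\,m''}$, where $\rho'$ is the rotation from rank $k$ to rank $k+d'$ and $\rho''$ is the rotation from rank $k+d'$ to rank $n$. Its total exponent in the $\sigma_i$ is
\[
m'(d'-1)+m''(2d'+d''-1)=m(d-1)+(d'm''-d''m').
\]
So $y$ is outside for $\beta_2$, and $x$ is outside for $\beta_0$. Finally, $\rho'^{\,m'}\rho''^{\,m''}\eta$ is the composite of the two steps in the sense of \eqref{trans}. For ${}^2\!A$ this uses $\bw_I^{-1}\bw_0=(\bw_I^{-1}\bw_J)(\bw_J^{-1}\bw_0)$, where $J$ has rank $k+d'$. We conclude by Lemma \ref{conj}.
\end{proof}

\section{The proof of the formula: $d$ strands}\label{sec:d}

\subsection{} Let $x,y$ be the parents of $z$, and write $\nu_x<\nu<\nu_y$ for the three slopes. A \textbf{path} consists of an $x$-move and a $y$-move, performed in either order. We give each move the bidegree \eqref{pred}, and each path the sum of the bidegrees of its moves.

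\begin{lemma}\label{omega}
For a $z$-move at $b$ we have $\omega=m(2b+d)+\mu m+\Delta U$. Here $\mu$ is a constant, and $U$ is a function of the multiset of positions of a symbol. Neither depends on $z$.
\end{lemma}

\begin{proof}
The sum $a+A$ is additive on products, and it equals $b+b'$ on $q^b\pm q^{b'}$. Suppose there are $n_0$ beads. Then \eqref{deg} gives $\Delta(a+A)=\Delta N+dn_0-cd(2b+d+1)/2$. Hence $\omega=c\nu d\,(2b+d+1-2n_0/c)$. We have $c\nu d=m$, except for ${}^2\!A$, where it is $m+d/2$. In that case the extra term is a linear combination of $(b+d)^2-b^2$ and $(b+d)-b$.
\end{proof}

Suppose that a path changes the multiset of positions by replacing $b$ with $b+d$. It is of the \textbf{first kind} if it has its $x$-move at $b$ and its $y$-move at $b+d_1$. Otherwise it is of the \textbf{second kind}, with its $y$-move at $b$ and its $x$-move at $b+d_2$. In either case one move ends at the intermediate position and the other starts there. Call the path \textbf{straight} if they use the same site, and \textbf{crossed} if not.

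A $z$-move $u\to u+z$ determines exactly one straight path of each kind. Indeed, the order of the two moves is forced by whether the intermediate site is occupied. Every straight path arises in this way. In a crossed path, the intermediate position is a single whose bead changes row.

\begin{lemma}\label{delta}
A straight path has the same $\delta$ as the corresponding $z$-move.
\end{lemma}

\begin{proof}
For ${}^2\!A$, the function $Z_{\theta+1/2}(\Deg)$ equals $(A-a)/2$ plus the function $Z_\theta(\Deg)$ of type $A$. So we may exclude ${}^2\!A$, and then $d\nu=d_1\nu_x+d_2\nu_y$.

Take the path of the first kind attached to $u\to u+z$, and let $v=u+x$. For each factor of \eqref{deg}, define its \emph{excess} to be the sum of its $\Delta Z$ over the two moves, each at its own slope, minus its $\Delta Z_\nu$ for the $z$-move. We must show that the total excess is zero.

For a difference of sites $w=(h,\epsilon)\neq0$, put $g_\theta(w)=Z_\theta(q^{|h|}-(-1)^\epsilon)$, and put $g_\theta(0)=0$. Then $g_\theta(w)=|h|\theta-(\!(|h|\theta+\epsilon/2)\!)$, where $(\!(\cdot)\!)$ is the sawtooth function, which vanishes at integers. It follows that
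\begin{equation}\label{g1}
g_\nu(w+z)=g_\nu(w)+d\nu\quad(h\ge0),\qquad Z_\nu\big([b+d]!/[b]!\big)=\tfrac m2(2b+d+1),
\end{equation}
and likewise for $x$ and $y$. If $|h|<d$, the polynomial has no zero with $\nu_x<\theta<\nu_y$. So in that case
\begin{equation}\label{g2}
g_\nu(w)-g_{\nu_x}(w)=\tfrac12\mathbf 1_x(w),\qquad g_{\nu_y}(w)-g_\nu(w)=\tfrac12\mathbf 1_y(w),
\end{equation}
where $\mathbf 1_x$ is the indicator function of the nonzero multiples of $x$.

By \eqref{g1}, the factor $E$ has excess $0$, and the factorials in the denominator contribute $-\frac12$. The factor $[n]!$ contributes $+\frac12$ if the $x$-move comes first, and $-\frac12$ if it comes second.

Next consider the pairs involving a bead $p\ne u,v$. Put $w=u-p=(h,\epsilon)$, so that $w$, $w+x$ and $w+z$ are nonzero. The excess is
\[
g_{\nu_x}(w+x)-g_{\nu_x}(w)+g_{\nu_y}(w+z)-g_{\nu_y}(w+x)-g_\nu(w+z)+g_\nu(w).
\]
If $h\ge0$ or $h\le-d$, this vanishes by \eqref{g1}, since $g$ is even. Otherwise \eqref{g2} turns it into
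\[
\tfrac12\big(\mathbf 1_x(w)-\mathbf 1_x(w+x)+\mathbf 1_y(w+x+y)-\mathbf 1_y(w+x)\big)=0.
\]

If $v$ is vacant, the $x$-move comes first, and the total is $-\frac12+\frac12=0$. If $v$ is occupied, the $y$-move comes first, and there remains the pair formed by the two moving beads. Its excess is
\[
\big(g_{\nu_y}(z)-g_{\nu_y}(x)\big)+\big(g_{\nu_x}(y)-g_{\nu_x}(z)\big)-\big(g_\nu(y)-g_\nu(x)\big).
\]
The first two brackets are $d_2\nu_y$ and $-d_1\nu_x$. Also $g_\nu(y)=d_2\nu_y-\frac12$ and $g_\nu(x)=d_1\nu_x+\frac12$. So this excess is $1$, and the total is $-\frac12-\frac12+1=0$.

For a path of the second kind, $x$ and $y$ are exchanged and every excess changes sign.
\end{proof}

\subsection{} We now solve the exact sequence.

\begin{proof}[Proof of Theorem \ref{step}]
We use induction on $d$, for all ranks at once. The case $d=1$ is Proposition \ref{one}. Let $d\geq2$, fix $\chi$ and $\La$, and put $M=M_z(\chi,\chi_\La)$ and $h=h_z(\chi,\La)$. By induction, the two product terms of Proposition \ref{les} together have a homogeneous basis indexed by the paths from $\La$ to a symbol of $\chi$.

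\emph{Step 1: positions and weights.} If $M$ has a class with a given $\omega$, then by exactness there are paths with both values $\omega\pm1$. A path with its $x$-move at $b$ and its $y$-move at $b'$ changes the multiset of positions by
\[
\{b+d_1\}+\{b'+d_2\}-\{b\}-\{b'\}.
\]
Suppose that nothing cancels here. Then $\chi$ and $\La$ determine $(b,b')$, except that $b$ and $b'$ can be exchanged when $d_1=d_2=1$. By Lemma \ref{omega} the exchange alters $\omega$ by $2|b-b'|$, which is not $2$. Hence $M=0$, and $h=0$ as well.

So we may assume that the change is $\{b+d\}-\{b\}$. Let $\omega_0$ be the value given by the formula of Lemma \ref{omega}. Since $d_1m_2-d_2m_1=1$, paths of the first kind have $\omega=\omega_0+1$ and paths of the second kind have $\omega=\omega_0-1$. Thus $M$ is concentrated in $\omega=\omega_0$. The exact sequence splits into two, one for each kind of path, and each of them contains one copy of $M$.

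\emph{Step 2: the general case.} Suppose that for one of the two kinds there is no crossed path. Then there are $h$ paths of that kind, and by Lemma \ref{delta} they all have the $\delta$ of \eqref{pred}. The map $M_yM_x\to M_xM_y$ raises $\delta$, so it vanishes on them. Hence $M$ has dimension $h$ and the required bidegree.

\emph{Step 3: crossed paths of both kinds.} This cannot occur when $d_1=d_2=1$. The two paths would leave the single $b+1$ in the same row, and so would end at the same symbol. But they remove beads from different rows in position $b$, because $m_2-m_1=1$.

So $d_1\ne d_2$, and both $b+d_1$ and $b+d_2$ are singles. A crossed path changes whether these two beads share a row, and a $z$-move does not. Therefore $h=0$, and we must show that $M=0$. The two crossed paths end at different symbols of $\chi$, which must be related by exchanging the rows. They agree outside the positions $b,\ b+d_1,\ b+d_2,\ b+d$. Thus
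\begin{equation}\label{singles}
\text{in the situation of Step 3, $\chi$ has no single beyond $b+d$.}
\end{equation}

Let $x'=(d',m')$ be the longer parent, so that $d'<d<2d'$. Let $b'$ be the last position among $b+d',b+2d',\dots$ which is occupied in a symbol of $\chi$. Perform an $x'$-move at $b'$, and call the resulting character $\chi'$. It has a single at $b'+d'>b+d$. The four positions $b,\ b+d,\ b',\ b'+d'$ are distinct.

The parents of $z+x'$ are $z$ and $x'$. Apply Proposition \ref{les} to $z+x'$, at the pair $(\chi',\chi_\La)$. Step 1 describes the positions and the value of $\omega$ for every nonzero entry of $M_z$. Since $d\ne d'$, in both products the factor $M_z$ must act at $b$ and the factor $M_{x'}$ at $b'$. So only one value of $\omega$ occurs. As in Step 1 we get $M_{z+x'}(\chi',\chi_\La)=0$, and hence
\[
\dim(M_{x'}M_z)(\chi',\chi_\La)=\dim(M_zM_{x'})(\chi',\chi_\La).
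\]

By \eqref{singles}, the entries of $M_z$ on the right fall under Step 2. So the right side counts the ways to reach $\chi'$ by an $x'$-move followed by a $z$-move. These moves involve disjoint positions and commute. By Step 2 and the vanishing of $h$ in Step 3, every entry of $M_z$ has dimension at least $h_z$. So the left side is at least the same count plus $\dim M\cdot\dim M_{x'}(\chi',\chi)$. Since $M_{x'}(\chi',\chi)\ne0$, we conclude that $M=0$.
\end{proof}

\section{The proof of the formula: all cuspidal pairs}

For a positive braid $\beta$, including its diagram automorphism, let $H_\chi(\beta)$ be the Poincar\'e polynomial in a variable $u$ of the multiplicity space of $\chi$ in $H^*_c(X(\beta))$. Here $X(\beta)$ is the usual Deligne--Lusztig variety of complete flags. The main theorems of \cite{BDR} state that $H_\chi$ is invariant under conjugation in the braid group, and that
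\begin{equation}\label{bdr}
H_\chi(\bw_0^2\beta)=u^{4N-2A_\chi}H_\chi(\beta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $j=1$ if $G$ is unitary and $\nu<1/2$, and let $j=0$ otherwise. Define $z=(d,m)$ by $\nu(z)=\nu+j$. We recall the classification of $e$-cuspidal pairs \cite{BMM}. The group $L$ is of the same classical type as $G$ in some rank $k=n-rd$, up to a torus. The symbol of $\lambda$ is a core, meaning that no $z$-move on it can be undone. Moreover, the core reached from a given symbol by undoing moves is unique up to exchanging the rows.

The last $rd$ coordinates of the vector $\xi$ of Section \ref{sec:periodic} form $r$ cycles of length $d$. Deform $\xi$, among eigenvectors with the same stabilizer, until these cycles have very different radii. The loop defined by $\xi$ then consists of $r$ concentric rotations by $m/d$ of a turn. Here we square the coordinates outside type $A$, and we first factor out the half turn $\eta$ in type ${}^2\!A$. Thus $\tau^j\beta_\xi$ is conjugate in the ribbon groupoid to the composite $\beta'$ of $r$ steps $\beta_z$. (In type $D$ we may also have to apply $\gamma$, which only permutes characters of equal degree.) We use this conjugation to identify the two Levi subgroups.

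By Theorem \ref{step} and \eqref{trans}, $M_{\beta'}(\chi,\psi)$ is concentrated in the degree $2\ell(\beta')-\pi_{\nu+j}(\chi)+\pi_{\nu+j}(\psi)$. Let $n_\psi$ be its dimension, and let $P_\psi(u)$ be the Poincar\'e polynomial of $M_{\beta_\xi}(\chi,\psi)$. The two spaces have the same Euler characteristic by Proposition \ref{virtual}(1), so $P_\psi(1)\ge n_\psi$.

Let $\alpha$ be any positive braid of $W_I$. Then $\bw_0^{2j}\alpha\beta_\xi$ is conjugate to $\bw_I^{2j}\alpha\beta'$. We apply \eqref{trans} to both, and \eqref{bdr} in $G$ and in $L$. Since $\pi_{\nu+1}=\pi_\nu+2A$, the result is
\begin{equation}\label{final}
\sum_\psi P_\psi(u)\,H_\psi(\alpha)=\sum_\psi n_\psi\,u^{2\ell(\beta_\xi)-\pi_\nu(\chi)+\pi_\nu(\psi)}\,H_\psi(\alpha),
\end{equation}
where $H_\psi$ is computed in $L$. Each $H_\psi(\alpha)$ is nonzero for some $\alpha$. Setting $u=1$ therefore gives $P_\psi(1)=n_\psi$ for all $\psi$.

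Now suppose that $P_\lambda\ne0$. Then the symbol of $\lambda$ is the core of that of $\chi$. Any $\psi$ with $n_\psi\ne0$ is obtained from $\chi$ by undoing $r$ moves, so it has the same symbol as $\lambda$. If this symbol labels only $\lambda$, each side of \eqref{final} has a single term, and the theorem follows. Otherwise it labels two characters $\lambda,\lambda'$ of the same degree, which are exchanged by $\gamma$. Add the equations \eqref{final} for $\alpha$ and $\gamma(\alpha)$, and cancel $H_\lambda(\alpha)+H_{\lambda'}(\alpha)$. This shows that $P_\lambda+P_{\lambda'}$ is a monomial of the required degree, and hence so is $P_\lambda$.
\end{proof}

\end{document}
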